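# A Dowker space of cardinality ℵ₁ in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that there is a Dowker space of cardinality $\aleph_1$, confirming a conjecture of M. E. Rudin. The space is locally countable, zero-dimensional and collectionwise normal. The construction uses Moore's L-space colouring and no guessing principle.

## 1. Introduction

A *Dowker space* is a normal Hausdorff space whose product with $[0,1]$ is not normal. Equivalently, it is a normal Hausdorff space that is not countably paracompact [3]. Countable regular spaces are paracompact, so the least conceivable size of a Dowker space is $\aleph_1$. Rudin conjectured that one of this size exists in ZFC [11, Conjecture 4].

**Previous results.** ZFC examples were found by Rudin in size $\aleph_\omega^{\aleph_0}$ [10], by Balogh in size $2^{\aleph_0}$ [1], and by Kojman and Shelah in size $\aleph_{\omega+1}$ [5]. The recent preprint [13] obtains size $\aleph_2$ and records the problem for $\aleph_1$ as open.

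Examples of size $\aleph_1$ were known under additional hypotheses, including:

- a Souslin tree (Rudin [9]);
- CH (Juhász, Kunen and Rudin [4]);
- $\clubsuit$ (de Caux [2]);
- a Luzin set (Todorčević [12]);
- the principle $\clubsuit_{\rm AD}$ (Rinot and Shalev [7]);
- the stick principle or $\diamondsuit(\mathfrak b)$ (Rinot, Shalev and Todorčević [8]);
- an $\mathrm{HFD}_w$, or $\operatorname{add}(\mathcal M)=\aleph_1$ [13].

We remove all additional hypotheses.

**Theorem (ZFC).** *There is a locally countable, zero-dimensional, collectionwise normal Hausdorff space of cardinality $\aleph_1$ that is not countably paracompact.*

In particular, neither $\mathrm{MA}_{\aleph_1}$ nor PFA excludes Dowker spaces of size $\aleph_1$. These questions are also recorded in [13].

**The idea.** We follow the classical plan used in [2, 7]: any two *large* closed sets meet, and some decreasing sequence of large closed sets has empty intersection. In those papers a guessing principle makes every uncountable closed set large. PFA refutes even the weakest form of $\clubsuit_{\rm AD}$ at $\omega_1$ [7], so we use a different notion of largeness.

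Our points are pairs $\xi<\eta<\omega_1$, and a set is large if it has uncountably many stationary columns. Moore's colouring makes large closed sets meet. This leaves many uncountable closed sets that are not large, and they must be separated.

For that purpose we declare certain *thin* sets to be clopen. There are enough thin sets to separate the closed sets with nonstationary columns (Lemma 6). Yet finitely many thin sets cannot stop a stationary column from accumulating (Lemma 3). These two lemmas are the new ingredients.

## 2. Preliminaries

Besides Fodor's lemma and the $\Delta$-system lemma, we use three standard facts.

- **Dowker's criterion** [3]. A normal space is countably paracompact iff for every decreasing sequence of closed sets $D_n$ with empty intersection there are open sets $G_n\supseteq D_n$ with empty intersection.
- **Ulam's theorem.** If a proper $\sigma$-ideal on a set of size at most $\aleph_1$ contains all singletons, then there are $\aleph_1$ pairwise disjoint sets outside the ideal.
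- **(Z)** In a Lindelöf space with a base of clopen sets, every open cover is refined by a partition into clopen sets. In particular, disjoint closed sets are separated by a clopen set. No separation axiom is needed: take a countable clopen refinement and disjointify it.

The only deep result we use is the following. Here $a(i)$ denotes the $i$-th element of a finite set $a$ of ordinals.

**Moore's theorem** ([6, Theorem 5.3], with the second family consisting of singletons). *There is $c:[\omega_1]^2\to2$ with the following property. Let $1\le k<\omega$, let $\mathcal F\subseteq[\omega_1]^k$ be uncountable and pairwise disjoint, let $B\subseteq\omega_1$ be uncountable, and let $\chi:k\to2$. Then there are $a\in\mathcal F$ and $\eta\in B$ such that $\max a<\eta$ and $c(a(i),\eta)=\chi(i)$ for all $i<k$.*

Fix such a $c$ and put
$$O_\gamma=\{\eta:\gamma<\eta<\omega_1,\ c(\gamma,\eta)=1\}.$$
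A *condition* is a finite partial function $p$ from $\omega_1$ to $2$. Its *pattern* is the sequence of its values, listed in the order of its domain. Put
$$[p]=\{\eta<\omega_1:\ \forall\gamma\in\operatorname{dom}p\ (\eta\in O_\gamma\iff p(\gamma)=1)\}.$$

Part (a) of the next lemma is the hereditary Lindelöf property from [6].

**Lemma 1.**

(a) *Every family of sets of the form $[p]$ has a countable subfamily with the same union.*

(b) *For every stationary $S\subseteq\omega_1$ there is $\theta(S)<\omega_1$ such that $S\cap[p]$ is stationary whenever $\operatorname{dom}p\subseteq\omega_1\setminus\theta(S)$.*

*Proof.* (a) Otherwise there are conditions $p_i$ and points $\eta_i\in[p_i]\setminus\bigcup_{j<i}[p_j]$ for $i<\omega_1$. Passing to a subsequence, we may assume that $p_i=p\cup q_i$, where the $q_i$ have nonempty pairwise disjoint domains and the same pattern. We may also assume that $\eta_j<\min\operatorname{dom}q_i$ whenever $j<i$.

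Apply Moore's theorem to $\{\operatorname{dom}q_i:i\text{ even}\}$ and $\{\eta_j:j\text{ odd}\}$. We obtain $i\ne j$ with $\max\operatorname{dom}q_i<\eta_j$ and $\eta_j\in[q_i]$. Then $i<j$ and $\eta_j\in[p]\cap[q_i]=[p_i]$, a contradiction.

(b) Otherwise there are nonempty conditions $p_i$ $(i<\omega_1)$ with pairwise disjoint domains such that each $S\cap[p_i]$ is nonstationary. We may assume that they have the same pattern. By (a), $S\cap\bigcup_i[p_i]$ is nonstationary. So $B=S\setminus\bigcup_i[p_i]$ is uncountable, contradicting Moore's theorem. ∎

Fix $r:\omega_1\to\omega$ all of whose fibres $r^{-1}\{n\}$ are stationary. By Moore's theorem with $k=1$, the set $\bigcup\{O_\gamma:\gamma\ge\alpha,\ r(\gamma)>n\}$ is co-countable for all $\alpha<\omega_1$ and $n<\omega$. By diagonal intersection, there is a club $\Lambda$ of nonzero limit ordinals such that
$$\forall\eta\in\Lambda\ \ \forall\alpha<\eta\ \ \forall n<\omega\ \ \exists\gamma\in[\alpha,\eta)\quad\big(r(\gamma)>n\text{ and }\eta\in O_\gamma\big).\tag{1}$$

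## 3. The space

Let
$$X=\{\langle\xi,\eta\rangle:\xi<\eta\in\Lambda\}.$$
The point $x=\langle\xi,\eta\rangle$ has *height* $h(x)=\eta$ and *rank* $r(\xi)$. The *columns* of a set $A\subseteq X$ are the sets $A^\xi=\{\eta:\langle\xi,\eta\rangle\in A\}$. For $I\subseteq\omega_1$ write $X(I)=h^{-1}[I]$. For intervals we abbreviate this to $X(\alpha,\beta]$ and $X(\alpha,\beta)$.

Call $A\subseteq X$ **negligible** if $h[A]$ is nonstationary. By Fodor's lemma, this holds iff all columns of $A$ are nonstationary. Call $A$ **large** if uncountably many of its columns are stationary. The negligible sets and the non-large sets both form $\sigma$-ideals, and $X$ is large.

### Two Boolean algebras

For $\gamma<\omega_1$ define
$$L_\gamma=\{\langle\xi,\eta\rangle\in X:\xi\le\gamma\},$$
$$U_\gamma=\{\langle\xi,\eta\rangle\in X:\ \xi=\gamma,\ \text{ or }\ (\xi<\gamma,\ r(\xi)<r(\gamma)\text{ and }\eta\in O_\gamma)\}.$$
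Every point of $U_\gamma$ has height greater than $\gamma$ and rank at most $r(\gamma)$. For finite $a\subseteq\omega_1$ put $U(a)=\bigcup_{\gamma\in a}U_\gamma$.

Let $\mathcal B$ be the Boolean algebra of subsets of $X$ generated by the sets $L_\gamma$ and $U_\gamma$. Let $\mathcal A$ be the algebra generated by these sets together with the sets $X(0,\gamma]$. Let $\mathcal B_\delta$ and $\mathcal A_\delta$ be the countable subalgebras obtained by using only indices $\gamma<\delta$.

If $\gamma\ge\delta$, then $U_\gamma$ misses $X(0,\delta]$, while $L_\gamma$ and $X(0,\gamma]$ contain it. Hence:

**(2)** Every member of $\mathcal B$ agrees on $X(0,\delta]$ with a member of $\mathcal B_\delta$. The same holds for $\mathcal A$ and $\mathcal A_\delta$.

Let $\tau_0$ be the topology with base $\mathcal B$. This is an auxiliary topology, and it need not be Hausdorff.

### Thin sets

A **block** is a triple $(\alpha,\beta,a)$, where $\alpha<\beta<\omega_1$ and $a$ is a finite subset of $[\alpha,\beta)$. Its *interval* is $(\alpha,\beta]$ and its *body* is
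$$U(a)\cap X(\alpha,\beta]\in\mathcal A.$$

A set is **thin** if it is the union of the bodies of a family of blocks with pairwise disjoint intervals. The family may be empty. The set is *thin in $I$* if the family can be chosen with all its intervals contained in $I$.

For $d<\omega$, let $\mathcal W_d(I)$ be the collection of unions of $d$ sets that are thin in $I$. In particular, the members of $\mathcal W_d(\delta)$ contain only points of height less than $\delta$. The definition immediately gives:

**(3)** If the sets $I_j\subseteq I$ are pairwise disjoint and $W_j\in\mathcal W_d(I_j)$ for each $j$, then $\bigcup_jW_j\in\mathcal W_d(I)$.

### The topology

Let $\tau$ be the topology generated by the members of $\mathcal A$, the thin sets, and the complements of thin sets. **Topological terms refer to $\tau$ unless $\tau_0$ is mentioned.**

The space $X$ is zero-dimensional and has cardinality $\aleph_1$. The sets $L_\gamma$ and $X(0,\gamma]$ separate points, so $X$ is Hausdorff. Each $X(0,\gamma]$ is countable, so $X$ is locally countable.

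**Lemma 2.** *Let $h(x)=\delta$. The sets*
$$\big(V\cap X(\alpha,\delta]\big)\setminus W,\qquad x\in V\in\mathcal B_\delta,\quad\alpha<\delta,\quad W\in\bigcup_{d<\omega}\mathcal W_d(\delta),$$
*form a base of clopen neighbourhoods of $x$.*

*Proof.* These sets are clopen and contain $x$, and their family is closed under finite intersections. So it suffices to show that every subbasic set containing $x$ includes one of them. For members of $\mathcal A$ this follows from (2).

Let $T$ be thin, and fix a family of blocks witnessing this. Suppose first that $\delta$ lies in the interval of one of these blocks, say $(\alpha,\beta,a)$. Then $T$ agrees on $X(\alpha,\delta]$ with $U(a)\in\mathcal B$, so the previous case applies to whichever of $T$ and $X\setminus T$ contains $x$.

Otherwise $x\notin T$, and $T\cap X(0,\delta]$ is the union of the bodies of the blocks whose intervals lie below $\delta$. This set belongs to $\mathcal W_1(\delta)$, so $X(0,\delta]\setminus T$ has the required form. ∎

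## 4. Closed sets modulo negligible sets

**Lemma 3.** *If $A\subseteq X$ is not negligible, then there is a club $E$ such that*
$$A\cap X(\alpha,\delta)\not\subseteq W$$
*whenever $\alpha<\delta\in E$, $d<\omega$ and $W\in\mathcal W_d(\delta)$.*

*Proof.* We may assume that $A=\{\xi\}\times S$ with $S$ stationary. Let $\theta=\max\{\theta(S),\xi+1\}$. For finite $a\subseteq\omega_1\setminus\theta$, put
$$S_a=S\setminus\bigcup_{\gamma\in a}O_\gamma.$$
By Lemma 1(b), $S_a$ is stationary. Since $\xi\notin a$, the set $\{\xi\}\times S_a$ misses $U(a)$.

Put $E_{-1}=\omega_1$. For $d\ge0$, let $E_d$ be the set of nonzero limit ordinals $\delta<\omega_1$ such that
$$\sup(S_a\cap E_{d-1}\cap\delta)=\delta$$
for every finite $a\subseteq\delta\setminus\theta$. By induction, each $E_d$ is a club. Since $S_a\cap\delta=S_{a\cap\delta}\cap\delta$, the displayed equality holds for every $\delta\in E_d$ and every finite $a\subseteq\omega_1\setminus\theta$.

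**Claim.** *Let $\alpha<\delta\in E_d$, let $a\subseteq\omega_1\setminus\theta$ be finite, and let $T_1,\dots,T_d$ be thin in $(\theta,\omega_1)$. Then*
$$A\cap X(\alpha,\delta)\not\subseteq U(a)\cup T_1\cup\dots\cup T_d.$$

We argue by induction on $d\ge0$, with witnessing families of blocks fixed for the $T_i$. Pick $\eta\in S_a\cap E_{d-1}\cap(\alpha,\delta)$. If $\langle\xi,\eta\rangle$ lies in no $T_i$, it is the required point. This covers the case $d=0$.

Otherwise we may assume that $\langle\xi,\eta\rangle$ lies in the body of a block $(\alpha',\beta',a')$ of $T_d$. Then $\theta\le\alpha'<\eta\le\beta'$, so $a'\subseteq\omega_1\setminus\theta$. The intervals of the blocks of $T_d$ are disjoint, so
$$T_d\cap X(\alpha',\eta)\subseteq U(a').$$
Since $\eta\in E_{d-1}$, the induction hypothesis gives a point of $A\cap X(\max\{\alpha,\alpha'\},\eta)$ outside $U(a\cup a')\cup T_1\cup\dots\cup T_{d-1}$. This point is also outside $T_d$, which proves the Claim.

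Let $E=\bigcap_dE_d\setminus(\theta+1)$. Suppose that $\alpha<\delta\in E$ and $W=T_1\cup\dots\cup T_d$, with each $T_i$ thin in $\delta$. In each $T_i$, at most one block has $\theta$ in its interval, and that interval ends below $\delta$. So the intervals not contained in $(\theta,\omega_1)$ have a common upper bound below $\delta$. Increase $\alpha$ past this bound, discard those blocks, and apply the Claim with $a=\emptyset$. ∎

For $A\subseteq X$ define
$$A^*=\{x\in X:\ A\cap V\text{ is not negligible whenever }x\in V\in\mathcal B\}.$$
This set is $\tau_0$-closed, and hence closed.

**Lemma 4.**

(a) *Every $L_\gamma$ is hereditarily Lindelöf in $\tau_0$.*

(b) *If $F$ is closed, then $F\setminus F^*$ and $F^*\setminus F$ are negligible.*

*Proof.* (a) The $\xi$-th column of a generator of $\mathcal B$ is $\emptyset$, $X^\xi$, or a set $X^\xi\cap O_\zeta$. So the $\xi$-th column of a $\tau_0$-open set is the trace on $X^\xi$ of a union of sets $[p]$. By Lemma 1(a), $\{\xi\}\times X^\xi$ is hereditarily Lindelöf in $\tau_0$. The set $L_\gamma$ is a countable union of such subspaces.

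(b) By (a), for each $\gamma$ the set $(F\setminus F^*)\cap L_\gamma$ is covered by countably many $V\in\mathcal B$ with $F\cap V$ negligible. Hence all columns of $F\setminus F^*$ are nonstationary.

For each $V\in\mathcal B$ such that $F\cap V$ is not negligible, let $E_V$ be the club given by Lemma 3 for $F\cap V$. The algebras $\mathcal B_\delta$ are countable and form a continuous increasing chain. So there is a club $E$ such that $\delta\in E_V$ whenever $\delta\in E$, $V\in\mathcal B_\delta$ and $E_V$ is defined.

Let $x\in F^*$ have height in $E$. Then every neighbourhood of $x$ listed in Lemma 2 meets $F$, so $x\in F$. Thus $h[F^*\setminus F]$ misses $E$. ∎

**Lemma 5.** *If $F$ is closed and large, then there are $n<\omega$ and a club $D\subseteq\Lambda$ such that $\langle\gamma,\delta\rangle\in F$ whenever $\gamma<\delta$ are in $D$ and $r(\gamma)>n$.*

*Consequently, any two large closed sets meet, and every large closed set has points of arbitrarily high rank.*

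*Proof.* Choose $n$ and an uncountable $\Xi\subseteq r^{-1}\{n\}$ such that $F^\xi$ is stationary for all $\xi\in\Xi$. Let $D_0$ be the club of limit points $\gamma$ of $\Xi$ such that $\theta(F^\xi)<\gamma$ for all $\xi\in\Xi\cap\gamma$.

Let $x=\langle\gamma,\delta\rangle\in X$ with $\gamma\in D_0$ and $r(\gamma)>n$. We show that $x\in F^*$.

Suppose that $x\in V\in\mathcal B$. Choose a finite set $s$ such that $V$ is a Boolean combination of the sets $L_\zeta,U_\zeta$ $(\zeta\in s)$. Pick $\xi\in\Xi\cap\gamma$ above all members of $s\cap\gamma$. Define a condition $p$ with domain $s\setminus\gamma$ by
$$p(\zeta)=1\iff x\in U_\zeta.$$
Let $y=\langle\xi,\eta\rangle$ with $\eta\in F^\xi\cap[p]$. For each $\zeta\in s$ we compare $x$ and $y$.

- If $\zeta<\gamma$, then neither point lies in $L_\zeta$ or in $U_\zeta$.
- If $\zeta\ge\gamma$, then both points lie in $L_\zeta$.
- If $\zeta\ge\gamma$ and $x\in U_\zeta$, then $r(\zeta)\ge r(\gamma)>r(\xi)$ and $\eta\in O_\zeta$. So $y\in U_\zeta$.
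- If $\zeta\ge\gamma$ and $x\notin U_\zeta$, then $\eta\notin O_\zeta$ and $\xi\ne\zeta$. So $y\notin U_\zeta$.

Therefore $y\in V$, and so $F\cap V\supseteq\{\xi\}\times(F^\xi\cap[p])$. This set is not negligible, because $\operatorname{dom}p$ lies above $\theta(F^\xi)$. Hence $x\in F^*$.

By Lemma 4(b), there is a club $D\subseteq D_0\cap\Lambda$ disjoint from $h[F^*\setminus F]$. This club is as required. The final assertions follow because every fibre of $r$ is stationary. ∎

## 5. Separating negligible closed sets

**Lemma 6.** *If $F$ is closed and negligible and $\Omega\supseteq F$ is open, then there is a negligible clopen set $K$ with $F\subseteq K\subseteq\Omega$.*

*Proof.* Choose a club $C$ disjoint from $h[F]$, with $0\in C$. A *gap* is an interval $J=(\mu,\nu)$, where $\mu<\nu$ are consecutive members of $C$. The negligible open set $Y=X(\omega_1\setminus C)$ is the disjoint union of the countable open sets $X(J)$. Write $F_J=F\cap X(J)$.

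We first find an open set $N\supseteq F$ whose closure is contained in $Y$.

**Step 1.** *For each gap $J=(\mu,\nu)$ there is an open set $N_J$ with $F_J\subseteq N_J\subseteq X(J)$ and the following property.*

**(4)** *If $V\in\mathcal A$, $d<\omega$, and $F_J\cap V$ is covered by a member of $\mathcal W_d(J)$, then $N_J\cap V$ is covered by a member of $\mathcal W_{d+1}(J)$.*

If $F_J=\emptyset$, take $N_J=\emptyset$. Otherwise, enumerate $F_J$ as $x_k=\langle\xi_k,\eta_k\rangle$ $(k<\omega)$, allowing repetitions.

By (2), it suffices to obtain (4) for $V$ in the countable algebra $\mathcal A_\nu$. List as $(V_j,d_j)$ $(j<\omega)$ all pairs in $\mathcal A_\nu\times\omega$ that satisfy the hypothesis of (4). For each $j$ choose $W_j\in\mathcal W_{d_j}(J)$ covering $F_J\cap V_j$. Then
$$\Omega_j=W_j\cup(X\setminus V_j)$$
is an open set containing $F_J$.

By (1), choose $\gamma_k$ such that
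$$\max\{\mu,\xi_k+1\}\le\gamma_k<\eta_k,\qquad r(\gamma_k)>r(\xi_k),\qquad\eta_k\in O_{\gamma_k}.$$
Then $x_k\in U_{\gamma_k}$, so
$$M_k=U_{\gamma_k}\cap X(\mu,\eta_k]\cap\bigcap_{j\le k}\Omega_j$$
is an open neighbourhood of $x_k$ contained in $X(J)$. Let $N_J=\bigcup_kM_k$.

Fix $j$. For $k>j$ we have $M_k\cap V_j\subseteq W_j$. The remaining sets $M_0,\dots,M_j$ are contained in the body of the single block
$$\Big(\mu,\ \max_{k\le j}\eta_k,\ \{\gamma_0,\dots,\gamma_j\}\Big),$$
whose interval is contained in $J$. So $N_J\cap V_j$ is covered by a member of $\mathcal W_{d_j+1}(J)$. This proves (4).

**Step 2.** *The closure of $N=\bigcup_JN_J$ is contained in $Y$.*

Let $x\in X$ have height $\delta\in C$. Then $x\notin F$. Since $F$ is closed, Lemma 2 gives $V\in\mathcal A$, $d<\omega$ and $W\in\mathcal W_d(\delta)$ such that
$$x\in V\subseteq X(0,\delta]\qquad\text{and}\qquad F\cap V\subseteq W.$$
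Fix $d$ families of blocks witnessing that $W\in\mathcal W_d(\delta)$.

Consider a gap $J=(\mu,\nu)$ with $\nu\le\delta$. An interval that meets $J$ without being contained in $J$ must contain $\mu$ or $\nu$. So at most $2d$ of the fixed blocks have such an interval. Let $R_J$ be the union of their bodies. Then $R_J\in\mathcal A$ and $R_J\subseteq W$.

The set $F_J\cap(V\setminus R_J)$ is covered by the bodies of those fixed blocks whose intervals lie in $J$. The union of these bodies belongs to $\mathcal W_d(J)$. By (4), there is $W'_J\in\mathcal W_{d+1}(J)$ covering $N_J\cap(V\setminus R_J)$.

Let $W'$ be the union of the sets $W'_J$ over all these gaps. By (3), $W'\in\mathcal W_{d+1}(\delta)$. Since $\delta\in C$, every other gap lies above $\delta$, and its set $N_J$ misses $V$. Therefore
$$N\cap V\subseteq W\cup W'.$$
So $V\setminus(W\cup W')$ is a neighbourhood of $x$ disjoint from $N$.

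**Step 3.** Apply (Z) in each countable space $X(J)$. We obtain a set $K$, clopen in $Y$, with $F\subseteq K\subseteq N\cap\Omega$. It is open in $X$ because $Y$ is open. It is closed in $X$ because $\overline K\subseteq\overline N\subseteq Y$. It is negligible because $Y$ is. ∎

## 6. Proof of the Theorem

**Proposition 7.** *Any two disjoint closed subsets of $X$ are separated by a clopen set. In particular, $X$ is normal.*

*Proof.* Let $F$ and $G$ be disjoint closed sets. We first separate them up to negligible errors.

By Lemma 5, we may assume that $F$ is not large. Choose $\gamma$ such that $F\setminus L_\gamma$ is negligible. The set $H=F^*\cap G^*$ is $\tau_0$-closed. It is negligible by Lemma 4(b), since
$$H\subseteq(F^*\setminus F)\cup(G^*\setminus G).$$

The $\tau_0$-open set $L_\gamma\setminus H$ is Lindelöf in $\tau_0$ by Lemma 4(a), and the traces of $F^*$ and $G^*$ on it are disjoint. By (Z), it can be partitioned into two $\tau_0$-open sets $P$ and $Q$ with
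$$P\cap G^*=\emptyset=Q\cap F^*.$$

By Lemma 6, there is a negligible clopen set $M\supseteq H$. Put $K=P\setminus M$. Both $K$ and its complement $Q\cup M\cup(X\setminus L_\gamma)$ are open, so $K$ is clopen. Moreover,
$$F\setminus K\subseteq(F\setminus F^*)\cup M\cup(F\setminus L_\gamma),\qquad G\cap K\subseteq G\setminus G^*.$$
Thus $F\setminus K$ and $G\cap K$ are negligible closed sets.

By Lemma 6 again, there are clopen sets $K_0$ and $K_1$ with
$$F\setminus K\subseteq K_0\subseteq X\setminus G,\qquad G\cap K\subseteq K_1\subseteq X\setminus F.$$
The clopen set $(K\setminus K_1)\cup K_0$ contains $F$ and misses $G$. ∎

**Proposition 8.** *$X$ is not countably paracompact.*

*Proof.* Let $D_n$ be the set of points of rank at least $n$. If $\langle\xi,\eta\rangle\notin D_n$, then its neighbourhood $U_\xi$ misses $D_n$. So the sets $D_n$ are closed. They are decreasing and have empty intersection.

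Let $G_n\supseteq D_n$ be open for each $n$. The closed set $X\setminus G_n$ has only points of rank less than $n$, so by Lemma 5 it is not large. Hence $\bigcup_n(X\setminus G_n)$ is not large. Since $X$ is large, $\bigcap_nG_n\ne\emptyset$. Now apply Dowker's criterion. ∎

Thus $X$ is a Dowker space of cardinality $\aleph_1$. One property remains to be checked.

**Proposition 9.** *$X$ is collectionwise normal.*

*Proof.* We first show that there is no discrete family $\{H_\alpha:\alpha<\omega_1\}$ of non-negligible closed sets. Suppose there is one, and choose $\xi_\alpha$ such that the $\xi_\alpha$-th column of $H_\alpha$ is stationary.

If the $\xi_\alpha$ take uncountably many values, we can split the family into two subfamilies with large unions. These unions are closed and disjoint, contradicting Lemma 5.

So we may assume that all $\xi_\alpha$ equal some $\xi$. Let $Z_\alpha=\bigcup_{\beta\ge\alpha}H_\beta$, which is closed. The $\tau_0$-closed sets $Z_\alpha^*\cap L_\xi$ decrease, so by Lemma 4(a) they are eventually constant. By Lemma 4(b), the set
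$$(Z_\alpha\setminus Z_{\alpha+1})\cap L_\xi=H_\alpha\cap L_\xi$$
is then negligible for all sufficiently large $\alpha$. This contradicts the choice of $\xi$.

Now let $\{F_i:i\in I\}$ be a discrete family of nonempty closed sets, so $|I|\le\aleph_1$. By the above, the set $I_0$ of indices $i$ with $F_i$ non-negligible is countable. Put $I_1=I\setminus I_0$ and $F=\bigcup_{i\in I_1}F_i$.

The sets $I'\subseteq I_1$ for which $\bigcup_{i\in I'}F_i$ is negligible form a $\sigma$-ideal containing all singletons. If this ideal were proper, Ulam's theorem would give an uncountable discrete family of non-negligible closed sets. Hence $F$ is negligible.

So $F\subseteq Y=X(\omega_1\setminus C)$ for some club $C$ containing $0$. As in Lemma 6, $Y$ is a disjoint union of countable open sets. By (Z), $Y$ can be partitioned into open sets each meeting at most one $F_i$. Thus the sets $F_i$ $(i\in I_1)$ have pairwise disjoint open neighbourhoods $\Omega_i$.

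In a normal space, every countable discrete family of closed sets can be separated by pairwise disjoint open sets. Apply this to $\{F_i:i\in I_0\}\cup\{F\}$, and intersect each $\Omega_i$ $(i\in I_1)$ with the resulting neighbourhood of $F$. This separates the whole family. ∎

The Theorem is proved.

## 7. Consequences

**Corollary 10 (ZFC).** *There is a Dowker space of cardinality $\kappa$ if and only if $\kappa$ is uncountable.*

*Proof.* Countable regular spaces are paracompact. For uncountable $\kappa$, take the topological sum of $X$ and a discrete space of size $\kappa$. ∎

**Corollary 11.** *If $2^{\aleph_0}=2^{\aleph_1}$, and in particular under $\mathrm{MA}_{\aleph_1}$ or PFA, there is a separable Dowker space of cardinality $\aleph_1$.*

*Proof.* Under the hypothesis, $X$ has at most $2^{\aleph_0}$ clopen subsets. So there is an independent family of sets $e_K\subseteq\omega$ indexed by the clopen sets $K\subseteq X$. On the disjoint union $X'=X\sqcup\omega$, take the topology generated by the sets $K\cup e_K$, the singletons of $\omega$, and their complements.

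This space is Hausdorff, and $\omega$ is dense in it by independence. It contains $X$ as a closed subspace, so it is not countably paracompact.

Let $F,G\subseteq X'$ be disjoint closed sets. By Proposition 7, some clopen $K\subseteq X$ contains $F\cap X$ and misses $G\cap X$. Put $K'=K\cup e_K$. The closed sets $F\setminus K'$ and $G\cap K'$ consist of isolated points, so they are clopen. Hence $(K'\setminus G)\cup(F\setminus K')$ is a clopen set containing $F$ and missing $G$. So $X'$ is normal. ∎

By Lemma 2, the weight of $X$ is at most $2^{\aleph_0}$. Our construction does not decide whether ZFC yields a first countable Dowker space, or one of weight $\aleph_1$.
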